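\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\{\pm1\}^n}
\newcommand{\zo}{\{0,1\}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\Rel}{\textsc{RelativeDT}}

\begin{document}

\title{Properly learning decision trees to high accuracy:\\ a faster algorithm and a nearly matching lower bound}
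\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an $n^{O(\sqrt{\log n})}$-time membership query algorithm that learns polynomial-size decision trees to error $1/\poly(n)$ under the uniform distribution and outputs a decision tree. At this accuracy the best previous bound was $n^{O(\log n)}$. The algorithm is one point on a tradeoff between running time and hypothesis size, which has the theorem of Blanc, Lange, Qiao, and Tan as an endpoint.

We also show that the square root is the right answer. If 3SAT on $m$ clauses requires randomized time $2^{m^{1-o(1)}}$, then this learning problem requires time $n^{(\log n)^{1/2-o(1)}}$, and the tradeoff is optimal in the same sense. Under that hypothesis, this gives a negative answer to the open problem of properly learning size-$s$ decision trees in $\poly(n,s,1/\eps)$ time.
\end{abstract}

\section{Introduction}

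A small decision tree is a description of a boolean function that a person can read and a machine can evaluate quickly. We study the cost of finding such a description. We have query access to a function $f$ that is, or is close to, a decision tree with $s$ leaves, and we want a decision tree that agrees with $f$ on most inputs.

Write $\opt_s$ for the distance, under the uniform distribution, from $f$ to the nearest size-$s$ tree. Blanc, Lange, Qiao, and Tan~\cite{BLQT} showed how to find a size-$s$ tree with error $\opt_s+\eps$ in time
\begin{equation}\label{eq:old}
\tilde O(n^2)\cdot(s/\eps)^{O(\log(1/\eps)+\log\log s)}.
\end{equation}
For $s=\poly(n)$ this is $n^{O(\log\log n)}$ when $\eps\ge1/\polylog(n)$, but it is $n^{O(\log n)}$ when $\eps=1/\poly(n)$. They asked whether $\poly(n,s,1/\eps)$ time is possible, even with $\opt_s=0$ and an output tree of any size~\cite[Open Problem 1]{Open}.

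Our main algorithmic result divides the $\log(1/\eps)$ in the exponent by a parameter $r$:

\begin{theorem}\label{thm:main}
For every integer $r\ge1$, given $s\ge2$, $\eps\in(0,\frac12)$, and query access to any $f:\bn\to\zo$, one can find in time
\[
\tilde O(n^2)\cdot(s/\eps)^{O\left(r+\frac{\log(1/\eps)}{r}+\log\log s\right)}
\]
a decision tree $T$ of size $s^r$ such that, w.h.p., $\Pr[T(\bx)\ne f(\bx)]\le(1+\eps^{1/r})\cdot\opt_s+\eps$. For $r=1$ the error is at most $\opt_s+\eps$.
\end{theorem}

The case $r=1$ is the theorem of~\cite{BLQT}. The choice $r=\lceil\sqrt{\log(1/\eps)}\,\rceil$ gives running time
\[
\tilde O(n^2)\cdot(s/\eps)^{O(\sqrt{\log(1/\eps)}+\log\log s)}.
\]
For $s=\poly(n)$, this is $n^{O(\sqrt{\log n})}$ at $\eps=1/\poly(n)$, and it stays $n^{O(\log\log n)}$ down to $\eps=2^{-(\log\log n)^2}$. As in~\cite{BLQT}, monotone targets do not require queries:

\begin{theorem}\label{thm:monotone}
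For monotone $f$, the guarantees of Theorem~\ref{thm:main} can be achieved from uniformly random labeled examples alone.
\end{theorem}

Our second main result is that these bounds are essentially optimal. It uses the randomized \emph{weak exponential time hypothesis} (weak ETH): for no constant $\gamma<1$ can 3SAT on $m$ clauses be solved with bounded error in time $2^{O(m^\gamma)}$.

\begin{theorem}\label{thm:lower}
Assume randomized weak ETH, and fix constants $0\le b<a\le1$ and $\eta\in(0,\frac12)$. Let $n=s$, $\log(1/\eps)=\lceil(\log s)^a\rceil$, and $r=\lceil(\log s)^b\rceil$. No membership query algorithm does any of the following under the uniform distribution.
\begin{enumerate}
\item Learn size-$s$ trees to error $\eps$, with an output tree of any size, in time $s^{(\log(1/\eps))^{1/2-\eta}}$.
\item Learn size-$s$ trees to error $\eps$, with an output tree of size $s^r$, in time $s^{(\log(1/\eps)/r)^{1-\eta}}$.
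\item Learn arbitrary targets to error $\opt_s+\eps$, with an output tree of any size, in time $s^{(\log(1/\eps))^{1-\eta}}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} and the first item place the complexity of the problem in~\cite{Open}, for $s,1/\eps=\poly(n)$, at $n^{(\log n)^{1/2\pm o(1)}}$. The second item (with $b=0$) and the third show that both concessions in Theorem~\ref{thm:main} are necessary. A polynomial improvement in the exponent $\log(1/\eps)$ of~\eqref{eq:old} requires a tree larger than $s$, and it also requires some loss on $\opt_s$.

Much less than weak ETH is needed to exclude polynomial time. We prove unconditionally that a $\poly(n,s,1/\eps)$-time learner would solve 3SAT in randomized time $2^{\sqrt m\,\polylog(m)}$.

\subsection{Background and context}

A learner is \emph{strongly proper} if it returns a tree of size $s$, and \emph{weakly proper} if it may return a larger tree. Ehrenfeucht and Haussler~\cite{EH} gave a weakly proper learner that works under every distribution. For the uniform distribution, Mehta and Raghavan~\cite{MR} gave a strongly proper dynamic program, and Blanc, Lange, and Tan~\cite{BLT} analyzed a greedy algorithm based on influences. The algorithm of~\cite{BLQT} restricts the dynamic program to influential variables. It is the closest work to ours, and to our knowledge~\eqref{eq:old} has not been improved since; it is, for example, the bound used in~\cite{BDF}. Table~\ref{table} compares the bounds at inverse-polynomial error.

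\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|c|}
\hline
Reference & Running time & Hypothesis size & Access & Error\\ \hline
\cite{EH} & $n^{O(\log n)}$ & $n^{O(\log n)}$ & Examples & $\eps$, if $\opt_s=0$\\ \hline
\cite{MR} & $n^{O(\log n)}$ & $s$ & Examples & $\opt_s+\eps$\\ \hline
\cite{BLQT} & $n^{O(\log n)}$ & $s$ & Queries & $\opt_s+\eps$\\ \hline\hline
{\bf Theorem~\ref{thm:main}} & $n^{O(\sqrt{\log n})}$ & $n^{O(\sqrt{\log n})}$ & Queries & $(1+o(1))\opt_s+\eps$\\ \hline
{\bf Theorem~\ref{thm:lower}} & $\ge n^{(\log n)^{1/2-o(1)}}$ & any & Queries & $\eps$, if $\opt_s=0$\\ \hline
\end{tabular}
\caption{Learning with decision tree hypotheses under the uniform distribution, for $s,1/\eps=n^{\Theta(1)}$. The last row assumes randomized weak ETH.}
\label{table}
\end{table}

\paragraph{Improper algorithms.} If the hypothesis need not be a tree, then $\poly(n,s,1/\eps)$ time suffices with queries~\cite{KM}, even agnostically~\cite{GKK}. Theorem~\ref{thm:lower} therefore separates proper from improper learning of decision trees under the uniform distribution.

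\paragraph{Earlier lower bounds.} Koch, Strassle, and Tan proved superpolynomial lower bounds for learning from random examples~\cite{KSTa}, and NP-hardness for learning with queries when the output size must be within a constant factor of $s$~\cite{KSTb,KSTc}. These results are in the distribution-free model, and the reductions design the distribution. Lower bounds for improper learning from examples or statistical queries~\cite{BFJ,Vardi} do not apply once membership queries are allowed. We know of no earlier superpolynomial lower bound for query learners under the uniform distribution.

\paragraph{On the hardness assumption.} We do not assume ETH itself. See~\cite{SH} for its status and for weaker hypotheses that can replace it; the deterministic form of weak ETH appears there and in~\cite{Bar}. Our reductions (Theorems~\ref{thm:agnostic} and~\ref{thm:realizable}) are unconditional, and they lose only a $\poly(\log\log s)$ factor in the exponent.

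\section{Overview of our approach}

\paragraph{The algorithm of \cite{BLQT}.} Their pruning lemma shows that, at a cost of $\eps$ in error, a tree can be made to query only variables of influence at least $\eps/\log s$. After smoothing the target there are $\poly((\log s)/\eps)$ such variables at each node. Searching through them to depth $\log(s/\eps)$ gives~\eqref{eq:old}.

\subsection{Our algorithm and its analysis}

We replace additive error by relative error. Suppose the target has mean $\mu$, which may be tiny, and we want excess error $\alpha\mu$. Then we may prune at a threshold of about $\alpha\mu/\log(s/\eps)$. The count in~\cite{BLQT} would allow $\poly(1/\mu)$ variables above this threshold. We show that there are only $\poly(\log(s/\eps)/\alpha)$, provided that the threshold at each node is scaled by the mean of the subfunction at that node.

This gives a learner with relative excess error $\alpha$ whose exponent is $\log(1/\alpha)+\log\log(s/\eps)$. We run it, run it again at every leaf of its output, and continue for $r$ rounds, in the manner of top-down boosting~\cite{KeM}. Each round multiplies the size by $s$ and, in the realizable setting, the error by about $\alpha$. So $\alpha\approx\eps^{1/r}$ suffices.

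\subsection{Our lower bounds}

Under the uniform distribution, the input to a decision tree is a random oracle, and the tree is an algorithm with few oracle queries. We cast the tree as the prover in Micali's proof system~\cite{Mic}, which is unconditionally sound against such provers. The name of a single variable can encode $\ell$ bits of a satisfying assignment. As a result, a tree of depth $d$ can produce a proof of about $\ell$ bits for a satisfiable formula of size about $d\ell$. For an unsatisfiable formula, even a tree of depth $d^3$ almost never finds an accepted proof.

It remains to build a total function that has a shallow tree exactly when proofs can be found. In the agnostic setting this is easy. In the realizable setting the tree must be correct and shallow on every input. For this we use a pointer construction adapted from G\"o\"os, Pitassi, and Watson~\cite{GPW} and Ambainis et al.~\cite{ABB}. It makes a tree without a proof pay a factor $r$ in depth, or else err with probability about $2^{-r\ell}$. Thus $\ell\approx\log(1/\eps)/r$, which is the exponent in Theorem~\ref{thm:main}.

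\section{Preliminaries}

Random variables are in boldface, and inputs are uniform unless we say otherwise. Logarithms are base $2$, and ``w.h.p.'' means with probability at least $0.99$. A tree has \emph{size $s$} if it has at most $s$ leaves, and \emph{depth $D$} if no path has more than $D$ queries. No path queries a variable twice. In a size-$s$ tree, at most an $s2^{-D}$ fraction of inputs follow a path longer than $D$.

For a restriction $\pi$ that fixes $|\pi|$ variables, $h_\pi$ is the corresponding subfunction of $h$. We identify a node of a tree with the restriction that leads to it. For $g,h:\bn\to[0,1]$ let $\dist(g,h)=\E|g(\bx)-h(\bx)|$. For boolean $g$, let $\opt_s(g)$ be its distance to the nearest size-$s$ tree and let $\bias(g)=\min\{\E g,1-\E g\}$.

\begin{definition}[Influence]
Let $\partial_ih=\frac12(h_{x_i=1}-h_{x_i=-1})$ and $\Inf_i(h)=\E|\partial_ih|$. Equivalently, $\Inf_i(h)=\dist(h,h_{x_i=b})$ for either $b\in\{\pm1\}$.
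\end{definition}

\begin{definition}[Smoothing]
A \emph{$\delta$-noisy copy} $\by$ of $x$ flips each coordinate of $x$ independently with probability $\delta/2$. We write $g_\delta(x)=\E[g(\by)]$.
\end{definition}

If $\bx$ is uniform, then $(\bx,\by)$ and $(\by,\bx)$ have the same distribution. In particular $\E g_\delta=\E g$. The lower bounds use the following form of the PCP theorem.

\begin{fact}[Quasilinear PCPs~\cite{BS,Din}]\label{fact:pcp}
There are a constant $\delta_0>0$ and a polynomial-time map from 3CNFs $\varphi$ with $m$ clauses to 3CNFs $\psi$ with $m\cdot\polylog(m)$ variables and clauses, with the following property. If $\varphi$ is satisfiable then so is $\psi$. Otherwise every assignment falsifies at least a $\delta_0$ fraction of the clauses of $\psi$.
\end{fact}

\section{A relative pruning lemma}

The three lemmas in this section control pruning, smoothing, and the number of influential variables, each on the scale of the mean of the function.

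\begin{definition}
A tree is \emph{$(\tau,\eps)$-influential} for $h:\bn\to[0,1]$ if the variable $x_i$ queried at each internal node $\pi$ satisfies $\Inf_i(h_\pi)\ge\tau\cdot(\E h_\pi+\eps)$.
\end{definition}

The first lemma follows by the induction of~\cite{BLQT}, with a threshold that varies from node to node.

\begin{lemma}[Relative pruning]\label{lem:prune}
Let $h:\bn\to[0,1]$ and $\tau,\eps>0$. For every tree $T$ of size $s$ and depth $D$ there is a tree $T'$ of size $s$ and depth $D$ that is $(\tau,\eps)$-influential for $h$ and satisfies
\[ \dist(T',h)\le\dist(T,h)+\tau D\,(\E h+\eps). \]
\end{lemma}

\begin{proof}
We induct on $D$, and also maintain that $T'$ queries only variables that occur in $T$. If $T$ is a leaf, take $T'=T$. Otherwise let $x_i$ be its root and $T_{-1},T_1$ its subtrees, and put $\nu=\E h+\eps$.

Suppose $\Inf_i(h)\ge\tau\nu$. Keep the root, and apply the inductive hypothesis to each pair $(T_b,h_{x_i=b})$. The means of the two subfunctions average to $\E h$, so the distance grows by at most $\tau(D-1)\nu$.

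Suppose $\Inf_i(h)<\tau\nu$. By the triangle inequality,
\[ \tfrac12\sum_b\dist(T_b,h)\le\tfrac12\sum_b\dist(T_b,h_{x_i=b})+\Inf_i(h)\le\dist(T,h)+\tau\nu. \]
Apply the inductive hypothesis to $(T_b,h)$ for the better of the two values of $b$.
\end{proof}

\begin{lemma}[Relative smoothing]\label{lem:smooth}
Let $g:\bn\to\zo$ and let $T$ be a depth-$D$ tree. Then
\[ |\dist(T,g_\delta)-\dist(T,g)|\le\delta D\,\big(\E g+\min\{\dist(T,g),\dist(T,g_\delta)\}\big). \]
\end{lemma}

\begin{proof}
Let $\by$ be a $\delta$-noisy copy of $\bx$. As $T$ is boolean, $\dist(T,g_\delta)=\Pr[T(\bx)\ne g(\by)]$, while $\dist(T,g)=\Pr[T(\by)\ne g(\by)]$. These differ by at most
\[ \Pr[T(\bx)\ne T(\by)]=2\Pr[T(\bx)=1,\,T(\by)=0]\le2\cdot\E T\cdot D\delta/2, \]
since some variable on the path of $\bx$ must be flipped. Finally, $\E T\le\E g+\dist(T,g)$, and likewise with $g_\delta$ in place of $g$.
\end{proof}

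The next lemma is the source of the speedup: its bound is logarithmic in $1/\eps$. The proof adapts the standard argument for the level-1 inequality~\cite[Chapter 5]{OD}.

\begin{lemma}[Few variables are relatively influential]\label{lem:count}
Let $g:\bn\to[0,1]$ and $\delta,\theta,\eps\in(0,1)$, and let $h$ be any restriction of $g_\delta$. The number of $i$ with $\Inf_i(h)\ge\theta\,(\E h+\eps)$ is at most $2(1+\ln(1/\eps))/(\theta\delta)^2$.
\end{lemma}

\begin{proof}
Averaging $g$ over the noise in the fixed coordinates shows that $h=u_\delta$ for a $[0,1]$-valued function $u$ of the free coordinates. Let $\mu=\E u=\E h$, and let $S$ be the set of indices in question. We may assume $S\ne\varnothing$, so that $0<\mu<1$.

Put $\rho=1-\delta$ and let $\by$ be a $\delta$-noisy copy of $x$. Then $\by_i$ has mean $\rho x_i$ and variance $1-\rho^2$. Write $u(y)=u'(y)+y_i\,\partial_iu(y)$, where neither $u'$ nor $\partial_iu$ depends on $y_i$. It follows that
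\[ \partial_ih(x)=\rho\,\E[\partial_iu(\by)]=\frac{\rho}{1-\rho^2}\,\E[u(\by)(\by_i-\rho x_i)]. \]
Let $\sigma_i(x)\in\{\pm1\}$ be the sign of $\partial_ih(x)$. For uniform $\bx$, let $\bZ=\sum_{i\in S}\sigma_i(\bx)(\by_i-\rho\bx_i)$. Since $\rho/(1-\rho^2)\le1/\delta$,
\[ \sum_{i\in S}\Inf_i(h)\le\frac1\delta\,\E[u(\by)\bZ]. \]
Given $\bx$, the summands of $\bZ$ are independent, have mean zero, and lie in intervals of length $2$. Hoeffding's lemma gives $\E e^{\lambda\bZ}\le e^{\lambda^2|S|/2}$ for all $\lambda>0$. Apply Jensen's inequality under the probability density $u(\by)/\mu\le1/\mu$:
\[ \frac\lambda\mu\,\E[u(\by)\bZ]\le\ln\E\Big[\frac{u(\by)}\mu\,e^{\lambda\bZ}\Big]\le\ln\frac1\mu+\frac{\lambda^2|S|}2. \]
Optimizing $\lambda$, we obtain $|S|\,\theta(\mu+\eps)\le(\mu/\delta)\sqrt{2|S|\ln(1/\mu)}$, that is,
\[ |S|\le\frac2{(\theta\delta)^2}\cdot\Big(\frac\mu{\mu+\eps}\Big)^2\ln\frac1\mu. \]
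If $\mu\ge\eps$, the expression after the dot is at most $\ln(1/\eps)$. If $\mu=\kappa\eps$ with $\kappa<1$, it is at most $\kappa^2(\ln(1/\eps)+\ln(1/\kappa))\le\ln(1/\eps)+1$.
\end{proof}

\section{Learning to relative error}

\begin{theorem}\label{thm:relative}
Given $s\ge2$, $\eps,\alpha,\zeta\in(0,\frac12)$, and query access to $g:\bn\to\zo$, one can find a tree $T$ of size $s$ and depth $D=O(\log(s/(\alpha\eps)))$ such that, with probability $1-\zeta$,
\[ \dist(T,g)\le\opt_s(g)+\alpha\,(\bias(g)+\eps). \]
The running time is $\tilde O(n^2)\cdot(D/\alpha)^{O(D)}\cdot\log^2(1/\zeta)$.
\end{theorem}

The algorithm is given in Figure~\ref{fig}. Its last step is the dynamic program of~\cite{MR,BLQT}. We first assume that all estimates have the stated accuracy.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\linewidth}
$\Rel(g,s,\eps,\alpha)$:
\begin{enumerate}
\item Estimate $\E g$ to within $\frac16$. If the estimate exceeds $\frac12$, replace $g$ by $1-g$ and complement the leaves of the final output.
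\item Set $\beta=\alpha/18$, $D=\lceil\log(s/(\beta\eps))\rceil$, $\delta=\tau=\beta/D$, and $h=g_\delta$.
\item Visit restrictions, starting from the empty one. At $\pi$, compute estimates $m_\pi$ of $\E h_\pi$ and $I_{\pi,i}$ of $\Inf_i(h_\pi)$, for every free $i$, each to within $\tau\eps/8$. Let
\[ S_\pi=\{i: I_{\pi,i}\ge\tfrac34\tau(m_\pi+\eps)\} \]
if $|\pi|<D$, and $S_\pi=\varnothing$ otherwise. Visit $\pi\cup\{x_i=b\}$ for all $i\in S_\pi$ and $b\in\{\pm1\}$.
\item For each visited $\pi$, longest first, and each $k\in[s]$, let $c(\pi,k)$ be the least of $m_\pi$, $1-m_\pi$, and the numbers
\[ \tfrac12\big(c(\pi\cup\{x_i=-1\},j)+c(\pi\cup\{x_i=1\},k-j)\big),\qquad i\in S_\pi,\ 1\le j<k. \]
These options stand for a $0$-leaf, a $1$-leaf, and a query to $x_i$. Return the tree that attains $c(\varnothing,s)$.
\end{enumerate}
\end{minipage}}
\caption{Searching over relatively influential trees.}
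\label{fig}
\end{figure}

The accuracy in Step 3 implies that, for $|\pi|<D$,
\begin{equation}\label{eq:sandwich}
\Inf_i(h_\pi)\ge\tau(\E h_\pi+\eps)\ \Longrightarrow\ i\in S_\pi\ \Longrightarrow\ \Inf_i(h_\pi)\ge\tfrac\tau2(\E h_\pi+\eps).
\end{equation}

\begin{claim}[Correctness]
The output $T$ satisfies $\dist(T,g)\le\opt_s(g)+\alpha(\bias(g)+\eps)$.
\end{claim}

\begin{proof}
Complementing $g$ changes neither $\opt:=\opt_s(g)$ nor $\bias(g)$. After Step 1 we have $\E g\le\frac23$, so $\nu:=\E g+\eps\le2(\bias(g)+\eps)$. Also $\opt\le\E g$.

Truncate an optimal tree at depth $D$. The result $T_1$ has $\dist(T_1,g)\le\opt+\beta\eps\le\nu$. Lemma~\ref{lem:smooth} gives $\dist(T_1,h)\le\opt+3\beta\nu$. Lemma~\ref{lem:prune} then gives a $(\tau,\eps)$-influential tree $T_2$ for $h$, of size $s$ and depth $D$, with $\dist(T_2,h)\le\opt+4\beta\nu$.

Step 4 minimizes the estimated distance to $h$ over all size-$s$ trees that query a member of $S_\pi$ at each internal node $\pi$. By~\eqref{eq:sandwich}, $T_2$ is such a tree. The estimated distance of each such tree is within $\tau\eps/8\le\beta\nu$ of its true distance. Hence $\dist(T,h)\le\opt+6\beta\nu\le2\nu$. A second use of Lemma~\ref{lem:smooth} gives $\dist(T,g)\le\opt+9\beta\nu$, as required.
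\end{proof}

\begin{claim}[Size of the search]\label{claim:size}
The algorithm visits $(D/\alpha)^{O(D)}$ restrictions.
\end{claim}

\begin{proof}
By~\eqref{eq:sandwich} and Lemma~\ref{lem:count}, $|S_\pi|\le8(1+\ln(1/\eps))/(\tau\delta)^2=O(D^5/\alpha^4)$. The search has depth $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We stop and return a single leaf if the bound of Claim~\ref{claim:size} is exceeded, so at most $K=n(D/\alpha)^{O(D)}$ estimates are made. A value $h_\pi(x)$ is estimated by averaging $g$ over noisy copies. Means and influences are estimated by averaging such values, or half their absolute differences, over random $x$. By Hoeffding's inequality, $\poly(1/(\tau\eps))\log^2(K/\zeta)$ queries per estimate make all of them accurate with probability $1-\zeta$. Each query takes $\tilde O(n)\cdot\poly(D)$ time to prepare. Since $s/\eps\le2^D$, the running time follows.
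\end{proof}

\section{Learning general and monotone target functions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=\eps^{1/r}/4$ and let $T^{(0)}$ be a single leaf. To form $T^{(j+1)}$, replace each leaf $\pi$ of $T^{(j)}$ by $\Rel(f_\pi,s,\eps,\alpha)$, run on the variables that $\pi$ leaves free. Output $T^{(r)}$, which has size $s^r$. There are at most $s^r$ calls, so with $\zeta=1/(100s^r)$ they all succeed w.h.p.

\emph{Correctness.} Let $e_j=\dist(T^{(j)},f)$. Summing over the leaves $\pi$ of $T^{(j)}$, we have
\[ \sum_\pi2^{-|\pi|}\opt_s(f_\pi)\le\opt_s\qquad\text{and}\qquad\sum_\pi2^{-|\pi|}\bias(f_\pi)\le e_j. \]
The first inequality holds because restrictions of an optimal tree have size $s$. The second holds because $T^{(j)}$ is constant on each leaf. Theorem~\ref{thm:relative} therefore gives $e_{j+1}\le\opt_s+\alpha(e_j+\eps)$, and so
\[ e_r\le(\opt_s+\alpha\eps)(1+\alpha+\dots+\alpha^{r-1})+\alpha^r\le(1+2\alpha)\,\opt_s+\frac\eps3+\frac\eps4. \]
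For $r=1$ the geometric sum equals $1$, and $e_1\le\opt_s+\eps$.

\emph{Efficiency.} Since $\alpha\ge\eps/4$, we have $D=O(\log(s/\eps))$. The total time is
\[ \tilde O(n^2)\cdot s^{O(r)}\cdot(D/\alpha)^{O(D)}\le\tilde O(n^2)\cdot(s/\eps)^{O(r+\log(1/\eps)/r+\log\log(s/\eps))}. \]
The contribution of $\log\log(1/\eps)$ is absorbed by $r+\log(1/\eps)/r\ge2\sqrt{\log(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Each function $g$ handled by $\Rel$ is a restriction of $f$ or of $1-f$. Smoothing and restricting preserve monotonicity, so $\partial_ih_\pi$ does not change sign. With $\by$ a $\delta$-noisy copy of $\bx$, it follows that
\[ \E h_\pi=\E[g(\by)\mid\bx\text{ agrees with }\pi],\qquad\Inf_i(h_\pi)=\big|\E[g(\by)\bx_i\mid\bx\text{ agrees with }\pi]\big|. \]
From an example $(\by,g(\by))$ we can generate $\bx$ as a noisy copy of $\by$. Rejection sampling enforces both $\pi$ and the restriction that defines $g$. Together these fix at most $rD$ variables, so the overhead is $2^{rD}=(s/\eps)^{O(r)}$.
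\end{proof}

\section{Decision trees as provers}

We now turn to lower bounds. From here on $d$ is a sufficiently large integer, $L=\lceil\log d\rceil$, and input bits are written as $0$ and $1$. Eventually $s=2^d$ and $\eps=2^{-t}$. Input bits are grouped into disjoint \emph{words}.

The next lemma is Micali's construction~\cite{Mic}, which builds on Kilian's~\cite{Kil}, with long blocks at the leaves of the hash tree. Its analysis is standard (see also~\cite{BCS}). We include it to obtain the parameters we need.

\begin{lemma}\label{lem:proofs}
There is a constant $c_0$ for which the following holds. Let $L^2\le\ell\le d$ and $p=L^2\ell$, and let $\varphi$ be a 3CNF with at most $d\ell/L^{c_0}$ clauses. There is a deterministic $\poly(d)$-time verifier $V^H(\omega)$, computable from $\varphi$, that takes a string $\omega\in\zo^p$ and has access to a table $H$ of $2^\ell\cdot\poly(d)$ bits, such that:
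\begin{enumerate}
\item $V$ reads $O(L^3)$ bits of $H$.
\item If $\varphi$ is satisfiable, some decision tree of depth $O(d/L)$ outputs, for every $H$, a string $\omega^\star$ that $V^H$ accepts.
\item If $\varphi$ is unsatisfiable, take any randomized algorithm that reads at most $d^3$ words of a uniformly random $H$ and lists at most $d^3$ strings. The probability that $V^H$ accepts a listed string is at most $d^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be the power of two in $(d/(2L^2),d/L^2]$. For $c_0$ large enough, the formula $\psi$ of Fact~\ref{fact:pcp} has at most $k\ell\le d^2$ variables and clauses. We view an assignment to $\psi$ as $k$ blocks of $\ell$ bits. Let $\lambda=14L$, and choose $J=O(L)$ with $(1-\delta_0/2)^J\le d^{-9}$. The table consists of three maps, each value of which is one word:
\[ H_0:\zo^\ell\to\zo^\lambda,\qquad H_1:\zo^\lambda\times\zo^\lambda\to\zo^\lambda,\qquad H_2:\zo^\lambda\to(\zo^\lambda)^J. \]
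An assignment labels a complete binary tree with $k$ leaves. The leaf for a block with contents $B$ gets $H_0(B)$, and an internal node gets $H_1$ of its children's labels. A root label $R$ \emph{selects} $J$ clauses: reduce each component of $H_2(R)$ modulo the number of clauses. A uniform component hits each clause with at least half its uniform probability.

A string $\omega$ specifies a root label $R$ and an \emph{opening} for each variable occurrence in the selected clauses. An opening consists of the contents of that variable's block and the labels of the siblings along the block's path to the root. This takes $O(L(\ell+L^2))\le p$ bits, and the remaining bits are ignored. The verifier recomputes each path, checks that it ends in $R$, and checks that the opened values satisfy the selected clauses. This proves the first item. For the second, compute all labels from a fixed satisfying assignment and then read $H_2(R)$. This takes at most $2k\lambda+J\lambda=O(d/L)$ bits.

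For the third item, extend the algorithm so that it runs $V$ on each listed string, and let it remember words instead of rereading them. It now makes at most $d^4$ reads. Say that a read of $H_1(A,A')$ \emph{mentions} $A$ and $A'$, and that a read of $H_2(R)$ mentions $R$. A read of $H_0$ or $H_1$ is \emph{bad} if its value equals the value of an earlier such read, or equals a string mentioned by this or an earlier read. Each value is fresh, so some read is bad with probability at most $3d^8\,2^{-\lambda}\le3d^{-6}$.

Just before $H_2(R)$ is read, decode an assignment $X_R$ from the earlier reads, as follows. Label the root $R$. If the label of an internal node is the value of an earlier read $H_1(A,A')$, label its children $A$ and $A'$. If the label of a leaf is the value of an earlier read $H_0(B)$, fill its block with $B$. Always use the first such read, and fill the remaining blocks with zeros. The word $H_2(R)$ is fresh, so $X_R$ satisfies all selected clauses with probability at most $d^{-9}$. The probability that this happens for some $R$ is at most $d^{-5}$.

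Suppose that no read is bad and that $V$ accepts a listed string with root $R$. Each opening gives a chain of reads, from some $H_0(B)$ up to $H_2(R)$, in which each value is mentioned by the next read. Since no read is bad, these reads occurred in that order, and each read before $H_2(R)$ is the only one with its value. The decoding therefore followed this chain, and $B$ is the corresponding block of $X_R$. So $X_R$ satisfies all selected clauses. The total probability is at most $3d^{-6}+d^{-5}\le d^{-4}$.
\end{proof}

\section{Hardness in the agnostic setting}

We begin with the simpler of our two reductions. Let $c=c_0+13$.

\begin{theorem}\label{thm:agnostic}
Let $L^5\le t\le d$. From a 3CNF $\varphi$ with at most $dt/L^c$ clauses, one can compute in time $2^{O(d)}$ a number $\theta$ and a circuit for a function $f$ of $2^d$ variables such that:
\begin{itemize}
\item[$\circ$] If $\varphi$ is satisfiable, then $\opt_{2^d}(f)\le\theta$.
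\item[$\circ$] Otherwise, every tree $T$ of size $2^{d^2}$ has $\dist(T,f)\ge\theta+4\cdot2^{-t}$.
\end{itemize}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:proofs} with $\ell=\lfloor t/L^3\rfloor$, so that $p\le t/L$. Let $\theta=\frac12-2^{-p-1}$. The input consists of $H$, a bit $y_\omega$ for every $\omega\in\zo^p$, and $p+1$ strings of $d^3+1$ bits each, padded with unused variables. Let $a_0,\dots,a_p$ be the parities of these strings, and let $a=(a_1,\dots,a_p)$. Define $f=y_a$ if $V^H(a)$ accepts, and $f=a_0$ otherwise.

If $\varphi$ is satisfiable, a tree of depth $d$ computes $\omega^\star$ and outputs $y_{\omega^\star}$. It is correct when $a=\omega^\star$, and correct with probability $\frac12$ otherwise. Its error is $\theta$.

If $\varphi$ is unsatisfiable, truncate $T$ at depth $d^3$. This affects at most a $2^{d^2-d^3}\le2^{-p}/d$ fraction of inputs. Conditioned on a leaf and on $H$, the parities are uniform and independent. Conditioned also on $a$, the value of $f$ is unbiased unless $y_a$ was queried and $V^H(a)$ accepts. Apply Lemma~\ref{lem:proofs} to the list of those $\omega$ for which $y_\omega$ was queried. The exceptional event has probability at most $d^{-4}\cdot d^3\,2^{-p}$. Hence $\dist(T,f)\ge\frac12-2^{1-p}/d\ge\theta+4\cdot2^{-t}$.
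\end{proof}

\section{Hardness in the realizable setting}

\begin{theorem}\label{thm:realizable}
Let $r\ge1$ and $t$ be integers with $rL^{14}\le t\le d$. From a 3CNF $\varphi$ with at most $dt/(rL^c)$ clauses, one can compute in randomized time $2^{O(d)}$ a circuit for a function $f$ of $2^d$ variables such that, with probability $1-o(1)$:
\begin{itemize}
\item[$\circ$] If $\varphi$ is satisfiable, then $f$ is computed exactly by a tree of depth $d$.
\item[$\circ$] Otherwise, every tree $T$ of size $2^{rd}$ has $\dist(T,f)\ge4\cdot2^{-t}$.
\end{itemize}
\end{theorem}

\subsection{The target function}

Apply Lemma~\ref{lem:proofs} with $\ell=\lfloor t/(rL^{12})\rfloor\ge L^2$, so that $L^4\le p\le t/(rL^{10})$. Let $C=rL^5$ and $G=\lfloor d/t\rfloor$. Let $W$ be the power of two in $(t/(2L^4),t/L^4]$, and let $M$ be the power of two in $[2WL,4WL)$. Then
\begin{equation}\label{eq:params}
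Cp\le W,\qquad GW\le d/L^4,\qquad GC\le d,\qquad GCW\ge rdL/4.
\end{equation}

For each $\omega\in\zo^p$, draw an independent uniform sequence $Q_\omega\in[W]^{2p}$. These sequences are the only randomness in the reduction. Their entries are always counted with multiplicity. For $Z\subseteq[W]$, let
\[ \List(Z)=\{\omega:\text{at least $p$ entries of $Q_\omega$ lie in $Z$}\}. \]
Note that $Z'\subseteq Z$ implies $\List(Z')\subseteq\List(Z)$.

\begin{claim}\label{claim:list}
With probability at least $1-2^{-W}$, every $Z$ with $|Z|\le W/16$ has $|\List(Z)|\le2W/p$.
\end{claim}

\begin{proof}
For fixed $Z$, each $\omega$ is listed independently with probability at most $2^{2p}16^{-p}=2^{-2p}$. Let $\kappa=\lceil2W/p\rceil$. A union bound over $Z$ and over sets of $\kappa$ strings bounds the failure probability by $2^W2^{p\kappa}2^{-2p\kappa}\le2^{-W}$.
\end{proof}

Fix sequences with this property. The input to $f$ consists of $H$ and of $G$ \emph{groups}, each with $C$ \emph{columns}. Column $i$ contains the following words:
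\begin{itemize}
\item[$\circ$] $W$ \emph{cells} $z_{i,1},\dots,z_{i,W}$, with values in $[W]$.
\item[$\circ$] $M$ \emph{flags}, with values in $[W]$. A flag is \emph{raised} if its value is $1$.
\item[$\circ$] A \emph{record} $(i,v)$ for each $v\in[W]$. It holds a \emph{payload} bit and, for every other column $j$ of the same group, a \emph{pointer} in $[M]$ to a flag of column $j$.
\end{itemize}
The pair $(i,v)$ \emph{fires} if all of the following hold:
\begin{enumerate}
\item[(F1)] No flag of column $i$ is raised.
\item[(F2)] Every pointer in record $(i,v)$ points to a raised flag.
\item[(F3)] The set $Z_{i,v}=\{w\in[W]:z_{i,w}\ne v\}$ has size at most $W/16$.
\item[(F4)] $V^H$ rejects every string in $\List(Z_{i,v})$.
\end{enumerate}
We define $f$ to be the XOR of the payloads of the pairs that fire. It has $2^\ell\poly(d)\le2^d$ variables, which we pad to $2^d$. It can be evaluated in time $2^{O(d)}$ by enumerating all $\omega$.

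\subsection{Proof of Theorem~\ref{thm:realizable}}

\begin{claim}[Completeness]
If $\varphi$ is satisfiable, then $f$ has a decision tree of depth $d$.
\end{claim}

\begin{proof}
The tree works in four steps.

First, it computes an accepted string $\omega^\star$. This takes $O(d/L)$ queries.

Second, in every column $i$ it reads the cells indexed by $Q_{\omega^\star}$. If $(i,v)$ fires, then $\omega^\star\notin\List(Z_{i,v})$ by (F4), so a strict majority of the $2p$ values read equal $v$. This leaves at most one candidate pair per column. The step takes $O(GCpL)$ queries.

Third, while some group has two candidates $(i,v)$ and $(j,v')$, the tree reads the pointer of record $(i,v)$ into column $j$, and the flag it points to. If that flag is raised, then $(j,v')$ violates (F1). If not, then $(i,v)$ violates (F2). Either way a candidate is discarded, so the step takes $O(GCL)$ queries.

Fourth, the tree checks (F1)--(F4), in order, for the remaining candidate of each group, if any, and reads its payload. The first three conditions take $O(ML+CL+WL)=O(WL^2)$ queries. If (F3) holds, then by Claim~\ref{claim:list} condition (F4) takes $(2W/p)\cdot O(L^3)=O(W)$ queries.

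The tree now knows $f$. By~\eqref{eq:params}, on every input it has made $O(d/L+GWL^2)=O(d/L)\le d$ queries.
\end{proof}

\begin{claim}[Soundness]
If $\varphi$ is unsatisfiable, then every tree $T$ of size $2^{rd}$ has $\dist(T,f)\ge4\cdot2^{-t}$.
\end{claim}

\begin{proof}
Run $T$ on a uniform input for at most $q=2rd$ queries. Whenever it queries a bit, \emph{reveal} the whole word that contains it. Call a column \emph{quiet} if at most $W/16$ of its words are revealed and none of its revealed flags is raised. If there is a quiet column, let $i$ be the first one and let $Z$ index its revealed cells. Then run $V^H$ on every string in $\List(Z)$, revealing the words that it reads.

The following events are determined by the transcript of revealed words, and each has probability $1-o(1)$.
\begin{enumerate}
\item \emph{$T$ has reached a leaf.} This fails with probability at most $2^{rd-q}$.
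\item \emph{There is a quiet column.} By~\eqref{eq:params}, $q/W\le8GC/L$. So at most $16q/W\le GC/4$ columns have too many revealed words. Each newly revealed flag is raised with probability $1/W$, so the expected number of revealed raised flags is at most $q/W$. By Markov's inequality, there are fewer than $GC/2$ of them with probability at least $1-16/L$.
\item \emph{$V^H$ accepts no string in $\List(Z)$.} Regard the input outside $H$ as private randomness. The list was then produced by an algorithm that read at most $q\le d^3$ words of $H$, and it has at most $2W/p\le d^3$ members. Lemma~\ref{lem:proofs} applies.
\item \emph{Every column has a flag that is unrevealed or raised.} Otherwise some column has no raised flag at all, which has probability at most $GC\,e^{-M/W}\le1/d$.
\end{enumerate}

Condition on a transcript for which all four events hold. The output of $T$ is now fixed, and the unrevealed words are independent and uniform. Since column $i$ is quiet, some record $(i,v)$ is unrevealed. In every other column of the same group, choose a flag that is unrevealed or raised. Let $\mathcal F$ be the event that
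\begin{itemize}
\item[$\circ$] no unrevealed flag of column $i$ is raised;
\item[$\circ$] the chosen flags are raised, and record $(i,v)$ points to them; and
\item[$\circ$] every unrevealed cell of column $i$ equals $v$.
\end{itemize}
Its conditional probability is at least
\[ 2^{-M}\cdot(WM)^{-C}\cdot W^{-W}\ge2^{-O(WL)}\ge2^{-O(t/L^3)}\ge20\cdot2^{-t}. \]
On $\mathcal F$, conditions (F1) and (F2) hold for $(i,v)$. Moreover $Z_{i,v}\subseteq Z$, which gives (F3) and, by the third event, (F4). So $(i,v)$ fires. Its payload is unrevealed, and neither $\mathcal F$ nor the set of firing pairs depends on it. Hence $T$ errs with probability $\frac12$ given $\mathcal F$. Altogether, $\dist(T,f)\ge(1-o(1))\cdot10\cdot2^{-t}$.
\end{proof}

These two claims prove Theorem~\ref{thm:realizable}.

\subsection{Proof of Theorem~\ref{thm:lower}}

Put $n=s=2^d$, $t=\lceil d^a\rceil$, $\eps=2^{-t}$, and $r=\lceil d^b\rceil$. Since $b<a$, we have $rL^{14}\le t\le d$ for large $d$.

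Suppose there is a learner as in the second item. Given a 3CNF with $m$ clauses, take the least sufficiently large $d$ with $dt/(rL^c)\ge m$, so that $m=d^{1+a-b-o(1)}$. Construct $f$ by Theorem~\ref{thm:realizable}. Run the learner for its allotted time, answering its queries with the circuit for $f$. Reject unless it returns a tree of size $s^r$. Otherwise estimate the error of that tree to within $\eps$, and accept if and only if the estimate is at most $2\eps$. By Theorem~\ref{thm:realizable}, this decides satisfiability with bounded error. The running time is
\[ s^{O((t/r)^{1-\eta})}=2^{O(d^{1+(a-b)(1-\eta)})}\le2^{O(m^\gamma)} \]
for a constant $\gamma<1$, contradicting weak ETH.

The first item follows from the second with $b=a/2$. Indeed, for large $d$ the exponent $t^{1/2-\eta}$ is at most both $r$ and $(t/r)^{1-\eta}$, and the size of the output is at most the running time.

For the third item, use Theorem~\ref{thm:agnostic} in the same way, with $dt/L^c\ge m$ and acceptance threshold $\theta+2\eps$. The learner's output has size at most $s^t\le2^{d^2}$. We have $m=d^{1+a-o(1)}$, and the running time is $2^{O(d^{1+a(1-\eta)})}$, again a contradiction. \qed

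\medskip
Finally, suppose a learner runs in time $\poly(n,s,1/\eps)$. Its output has size at most $s^L$ for large $d$. The same procedure with $t=d$ and $r=L$ then decides formulas with $d^2/L^{c+1}$ clauses in time $2^{O(d)}$. This is the $2^{\sqrt m\,\polylog(m)}$-time algorithm claimed in the introduction.

\section{Conclusion}

For $\log(1/\eps)=(\log s)^a$ with $0<a\le1$, and under weak ETH, we have determined the exponent of $s$ in the cost of properly learning decision trees, up to a factor $(\log s)^{o(1)}$. It is $\sqrt{\log(1/\eps)}$ for weakly proper learning in the realizable setting. It is $\log(1/\eps)$ if one insists on a tree of size $s$, or on error $\opt_s+\eps$.

The case of constant $\eps$ remains open. There Theorem~\ref{thm:main} does not improve on the $n^{O(\log\log n)}$ bound of~\cite{BLQT}, and our reductions do not apply. The gap between $2^{O(d)}$ and $2^{O(d\log d)}$ is finer than weak ETH can distinguish, so a lower bound for that case would seem to need a sharper assumption. We also do not know whether Theorem~\ref{thm:lower} holds for monotone targets.

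\end{document}
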